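\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\Ring}{\mathcal R}
\newcommand{\G}{\mathcal G}
\newcommand{\HFa}{\widehat{HF}}
\newcommand{\CFa}{\widehat{CF}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\spinc}{\mathfrak s}
\newcommand{\SpinC}{\mathrm{Spin}^c}
\newcommand{\PD}{\mathrm{PD}}

\title{Knot Floer homology and cobordisms of knot complements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a null-homologous knot in a closed three-manifold. We prove that its knot Floer complex modulo $UV$, together with the flip map which enters the surgery formula, is equivalent to the bordered Floer invariant of its complement. This was conjectured by Hanselman. We then show that if the complements of two knots in homology spheres are rationally homology cobordant, their immersed curves have an essential component in common. As an application, no fiber of a Seifert fibered homology sphere other than $S^3$ bounds a piecewise-linear disk in a rational homology ball. We also treat knots in $S^3$ with $\varepsilon\neq 0$. Homology cobordisms between their complements preserve meridians, and the cores of their $1/n$ surgeries, for large $n$, are linearly independent in homology concordance modulo knots in $S^3$.
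\end{abstract}

\maketitle

\section{Introduction}

Knot Floer homology~\cite{Knots,Rasmussen} assigns to a null-homologous knot $K\subset Y$ a chain complex $CFK(Y,K)$ over $\F[U,V]$, where $\F=\Z/2\Z$. Setting one variable equal to $0$ and the other equal to $1$ gives two models for $\CFa(Y)$, one for each basepoint. Sliding the basepoint along $K$ identifies their homologies, by an isomorphism $\Psi$ called the \emph{flip map}. Ozsv\'ath and Szab\'o~\cite{RatSurg} showed that the complex and the identification of its two specializations compute the Floer homology of every rational surgery on $K$. When $Y=S^3$ there is only one candidate for $\Psi$. In general it carries information which the complex does not.

Bordered Floer homology~\cite{LOT} gives a second way to compute the same groups. In the form due to Hanselman, Rasmussen and Watson~\cite{HRW}, it assigns to the exterior $X$ of $K$ a collection $\Gamma(X)$ of immersed curves with local systems in the punctured torus. These curves do not depend on a choice of meridian, and they compute $\HFa$ of any gluing along $\partial X$.

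The first aim of this paper is to show that the two theories agree. Let $\Ring=\F[U,V]/(UV)$. From a collection of curves $\Gamma$ and a meridian one reads off a complex $C(\Gamma)$ over $\Ring$, and an isomorphism $\phi(\Gamma)$ between the homologies of its two specializations. The recipe is given in Subsection~\ref{subsec:Curves}.

\begin{theorem}\label{thm:Same}
Let $K$ be a null-homologous knot in a closed, oriented three-manifold $Y$, with exterior $X$. There is a graded homotopy equivalence
\[ CFK(Y,K)\otimes\Ring\;\simeq\; C(\Gamma(X)) \]
which carries the flip map $\Psi$ to $\phi(\Gamma(X))$.
\end{theorem}

For $Y=S^3$ this is due to Lipshitz, Ozsv\'ath and Thurston~\cite[Chapter~11]{LOT}; see also~\cite{HRW2,KWZ}. Hanselman~\cite{Hanselman} proved that a complex over $\Ring$ with a flip map is represented by a unique collection of curves, and conjectured that these are the bordered curves (Conjecture~1.5 there). Theorem~\ref{thm:Same} proves this conjecture for null-homologous knots, which are the knots treated in that paper. In particular, the data of the surgery formula determine $\HFa$ of every gluing along $\partial X$. They also determine the flip map of the core of a $1/n$ surgery, whose complex can be computed as in~\cite{HeddenLevine}. Zemke~\cite{ZemkeBordered} has built a different bordered theory directly from the surgery formula.

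Each description has an advantage. The curves are indifferent to the meridian, while the complex is functorial under cobordisms and remembers $HF^\infty$. Our second theorem uses both.

Let $X$ and $X'$ be exteriors of knots in integer homology spheres, and let $h\colon\partial X\to\partial X'$ be an orientation-preserving diffeomorphism. We say that $X$ and $X'$ are \emph{rationally homology cobordant along $h$} if $-X\cup_hX'$ bounds a smooth four-manifold into which both $X$ and $X'$ include by rational homology equivalences. When $h$ matches the meridians, the knots are \emph{rationally homology concordant}: they cobound an annulus in a rational homology cobordism. A component of $\Gamma(X)$ is \emph{essential} if its homology class in the torus is non-zero.

\begin{theorem}\label{thm:Cobordism}
If $X$ and $X'$ are rationally homology cobordant along $h$, then $h$ carries the curve underlying some essential component of $\Gamma(X)$ to the curve underlying a component of $\Gamma(X')$.
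\end{theorem}

For concordances of knots in $S^3$, this is the known invariance of the curve $\gamma_0$; see~\cite{HW}. The invariants of homology concordance in~\cite{HLL,DHST2} are extracted from the complex alone. The new point here is that the flip map can attach reduced Floer homology to the part of the complex which carries $HF^\infty$. That reduced homology then survives every homology concordance.

We give three applications.

\subsection{Applications to piecewise-linear disks}

Levine~\cite{Levine} found a knot in the boundary of a contractible four-manifold which bounds no piecewise-linear disk in any rational homology ball. Further examples were constructed in~\cite{HLL,Zhou,DHST2}. It turns out that the most familiar knots in homology spheres already have this property.

\begin{theorem}\label{thm:Simple}
Let $K$ be a knot in an integer homology sphere $Y$, and suppose that its exterior has at least two $L$-space fillings. If $K$ is rationally homology concordant to a knot in an integer homology sphere $Y'$, then
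\[ \dim\HFa(Y')\geq\dim\HFa(Y). \]
\end{theorem}

\begin{cor}\label{cor:Seifert}
No fiber, regular or singular, of a Seifert fibered integer homology sphere other than $S^3$ bounds a piecewise-linear disk in a rational homology ball.
\end{cor}

This applies, for example, to $\Sigma(2,3,13)$ and $\Sigma(2,5,7)$, which bound contractible manifolds.

\subsection{On meridians}

By the theorem of Gordon and Luecke~\cite{GL}, a homeomorphism between complements of non-trivial knots in $S^3$ preserves meridians. Here is an analogue for cobordisms, in terms of Hom's invariant $\varepsilon$~\cite{Hom}.

\begin{theorem}\label{thm:Meridian}
Let $K,K'\subset S^3$ be knots with $\varepsilon(K)\neq0$. If their exteriors are rationally homology cobordant along $h$, then $h$ takes the meridian of $K$ to the meridian of $K'$, up to sign.
\end{theorem}

\subsection{Cores of surgeries}

Knots in integer homology spheres form a group $\mathcal C$ under connected sum, modulo rational homology concordance. Let $\mathcal L\subset\mathcal C$ be the subgroup generated by all knots in $L$-spaces, including $S^3$, and by the unknots in all homology spheres. For $K\subset S^3$, let $K_n\subset S^3_{1/n}(K)$ denote the core of the surgery.

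\begin{theorem}\label{thm:Cores}
For every knot $K\subset S^3$ with $\varepsilon(K)\neq0$ there is an $m_0$ such that the classes $\{K_n\}_{n\geq m_0}$ are linearly independent in $\mathcal C/\mathcal L$. The same holds for $\{K_n\}_{n\leq -m_0}$.
\end{theorem}

Independent families modulo knots in $S^3$ were first found by Zhou~\cite{Zhou}, and an infinite-rank summand by Dai, Hom, Stoffregen and Truong~\cite{DHST2}. Theorem~\ref{thm:Cores} produces such a family from any knot with $\varepsilon\ne0$.

Theorems~\ref{thm:Meridian} and~\ref{thm:Cores} fail in the topological category. The positive Whitehead double of the right-handed trefoil has $\varepsilon=1$ and is topologically slice~\cite{FQ}. Its exterior is therefore topologically homology cobordant to a solid torus, which has many meridians.

We should be plain about the scope of these results. Theorem~\ref{thm:Same} concerns the theory modulo $UV$, and the companion conjectures of~\cite{Hanselman} for the full theory are not proved here. We also make no progress on the central open problems about Dehn surgery, such as the cabling and Berge conjectures. In that respect this is a more modest contribution than~\cite{RatSurg}.

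\subsection{Organization}

Section~\ref{sec:Prelim} fixes conventions and states the results that we quote. Theorem~\ref{thm:Same} is proved in Section~\ref{sec:Same}. Section~\ref{sec:Strips} contains the linear algebra behind Theorem~\ref{thm:Cobordism}, which is proved in Section~\ref{sec:Cobordism}. The applications are deduced in Sections~\ref{sec:Fillings} and~\ref{sec:Cores}.

\section{Preliminaries}\label{sec:Prelim}

\subsection{The knot complex and its flip map}

Given a doubly-pointed Heegaard diagram, the differential of $CFK(Y,K)$ counts a disk with weight $U^{n_w}V^{n_z}$. The variable $V$ raises the Alexander grading by one, and $U$ lowers it by one. The \emph{vertical complex}, where $(U,V)=(0,1)$, is $\CFa(Y,w)$. The \emph{horizontal complex}, where $(U,V)=(1,0)$, is $\CFa(Y,z)$. The flip map
\[ \Psi\colon\HFa(Y,w)\longrightarrow\HFa(Y,z) \]
is induced by moving the basepoint along an arc of $K$.

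We use the following facts from~\cite{ZemkeGraph}. A cobordism with a path joining the basepoints induces a map on $\HFa$. This map depends only on the homotopy class of the path and obeys the composition law. Moving a basepoint around a null-homologous loop induces the identity. In particular, both arcs of $K$ give the same map $\Psi$.

\subsection{Immersed curves}\label{subsec:Curves}

Identify $H_1(\partial X;\R)$ with $\R^2$, so that the longitude $\lambda$ is horizontal and the meridian $\mu$ is vertical. Put the punctures at $(\Z+\frac12)^2$. We call the lines $x\in\Z$ \emph{walls}, the lines $x\in\Z+\frac12$ \emph{columns}, and the lines $y\in\Z+\frac12$ \emph{rows}.

For each $\SpinC$ structure, the curves $\Gamma(X)$ lift to closed curves in the cylinder obtained by dividing the punctured plane by $\lambda$~\cite[Theorem~1.7]{HRW}. The punctured plane retracts onto the square grid with vertex set $\Z^2$. So each curve is represented by a unique edge path without backtracking, and we always use this representative.

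A horizontal edge crosses a column at an integer \emph{height}. Two consecutive horizontal edges are joined by a segment in a wall. This segment is called a \emph{turn} if the two edges cross the same column, and a \emph{passage} otherwise. A turn has positive length and lies to the right or to the left of its column. A passage may have length zero.

The complex $C(\Gamma)$ is generated over $\Ring$ by the horizontal edges in the cylinder. The Alexander grading is given by the height~\cite[Section~4]{HRW2}. A right turn of length $\ell$ contributes an arrow of weight $V^\ell$ from its upper edge to its lower edge. A left turn of length $\ell$ contributes an arrow of weight $U^\ell$ from its lower edge to its upper edge.

Write $e^-$ and $e^+$ for the edges on the left and on the right of a passage. The edges $e^-$ form a basis for the vertical homology, and the edges $e^+$ form a basis for the horizontal homology. We set $\phi(\Gamma)[e^-]=[e^+]$.

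If a component carries a local system, each of its edges is replaced by a copy of the fiber, and the holonomy is inserted at one place. This changes none of the arguments below, and we suppress it.

By the pairing theorem~\cite[Theorem~1.2]{HRW}, for a slope $\alpha\neq\lambda$ we have
\begin{equation}\label{eq:Pairing}
\dim\HFa(X(\alpha))=\sum_{\gamma\subset\Gamma(X)} k_\gamma\, i(\gamma,\alpha),
\end{equation}
where $k_\gamma$ is the rank of the local system and $i$ is the minimal intersection number in the punctured torus. In particular, for a knot in an integer homology sphere $L$-space there is exactly one passage. There is then exactly one essential component $\gamma_0$, and it wraps once around the cylinder.

\subsection{Coefficient maps}\label{subsec:Coefficients}

Choose a longitude $\lambda'=\lambda+N\mu$, and a bordered Heegaard diagram $\mathcal H$ for $X$ with parametrization $(\mu,\lambda')$. The $\alpha$-arcs divide $\partial\mathcal H$ into four arcs $\rho_0,\rho_1,\rho_2,\rho_3$. Choose a point $z_j\in\rho_j$. After winding, we may assume that $\mathcal H$ is admissible with each $z_j$ as its basepoint.

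For every cyclic interval $I\subset\Z/4\Z$ of length at most three, including the empty one, there is a coefficient map $D_I$~\cite[Section~11.6]{LOT}. These maps form a type $D$ structure $M$ over the algebra spanned by the two idempotents $\iota_0,\iota_1$ and the $\rho_I$. Here $\rho_I\rho_J=\rho_{IJ}$ if the concatenation $IJ$ is again such an interval, and $\rho_I\rho_J=0$ otherwise. Discarding the intervals which contain $j$ leaves the ordinary bordered invariant $M_j$ of the diagram $(\mathcal H,z_j)$.

The structure $M$ is the part of length at most three in the extension of $M_0$ constructed in~\cite[Appendix]{HRW}. By the structure theorem and the uniqueness of extensions (Theorem~1.5 and Section~4 of that paper), $M$ is homotopy equivalent to the structure $M(\Gamma)$ read from $\Gamma=\Gamma(X)$, as follows.

The horizontal edges give the generators in idempotent $\iota_0$. The vertical edges, drawn in the basis $(\lambda',\mu)$, give the generators $\eta$ in idempotent $\iota_1$. Turns contribute the chains
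\begin{align*}
\text{left turn:}\quad & e\xrightarrow{\,3\,}\eta_1\xrightarrow{23}\cdots\xrightarrow{23}\eta_\ell\xrightarrow{\,2\,}e',\\
\text{right turn:}\quad & e\xrightarrow{\,1\,}\eta_1\xrightarrow{01}\cdots\xrightarrow{01}\eta_\ell\xrightarrow{\,0\,}e'.
\end{align*}
Changing $N$ adds the same vertical displacement to every passage. We fix $N$, large and of the appropriate sign, so that every passage contributes a chain
\begin{equation}\label{eq:Passage}
e^-\xrightarrow{123}\eta_1\xrightarrow{23}\cdots\xrightarrow{23}\eta_m\xrightarrow{\,2\,}e^+,\qquad m\geq3.
\end{equation}
Finally, each arrow labelled $I$ is accompanied by an arrow in the opposite direction, labelled by the interval complementary to $I$. There are no other arrows.

\subsection{Cobordism maps}\label{subsec:Maps}

Let $Y$ and $Y'$ be integer homology spheres. Let $W$ be a rational homology cobordism between them, containing an annulus $A$ from $K$ to $K'$. For each $\spinc\in\SpinC(W)$, Zemke~\cite{ZemkeLink,ZemkeGradings} defines a chain map
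\[ F_{\spinc}\colon CFK(Y,K)\longrightarrow CFK(Y',K') \]
over $\F[U,V]$. It preserves both Maslov gradings, and hence the Alexander grading.

Setting $V=1$ gives the usual map of $(W,\spinc)$ on $CF^-$, for a path in $A$ joining the $w$ basepoints. Setting $U=1$ gives the map of $(W,\spinc-\PD[A])$, for a parallel path joining the $z$ basepoints. These maps induce isomorphisms on $HF^\infty$~\cite[Section~9]{AbsGraded}.

\section{The proof of Theorem~\ref{thm:Same}}\label{sec:Same}

The idea is to apply the pairing theorem to one diagram twice, with the basepoints $z_1$ and $z_2$. In the meridional filling these are the two basepoints of the knot. In the longitudinal filling they lie in the same region. The two-handle map from the second filling to the first will therefore determine the flip map.

\subsection{The two fillings}

Let $\mathcal H_\mu$ and $\mathcal H_{\lambda'}$ be the standard genus one diagrams for the solid tori with meridians $\mu$ and $\lambda'$. Each has one generator, called $x$ and $y$ respectively, and two regions.

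In $\mathcal H_\mu$ one region meets $\rho_0$ and $\rho_1$, and the other meets $\rho_2$ and $\rho_3$. The closed diagram $\mathcal H_\mu\cup\mathcal H$, with $z=z_1$ and $w=z_2$, represents $(Y,K)$. In $\mathcal H_{\lambda'}$ one region meets $\rho_1$ and $\rho_2$, and the other meets $\rho_3$ and $\rho_0$.

Let $A_\mu^j$ and $A_{\lambda'}^j$ be the type $A$ modules with basepoint $z_j$. In $A_\mu^j$ we record the multiplicity of the other knot basepoint. By~\cite[Section~11.4]{LOT} and the cyclic symmetry of the diagrams, their non-trivial operations are
\begin{align*}
A^1_\mu:&\quad m(x,\rho_3,\rho_{23}^{\,i},\rho_2)=U^{i+1}x,\\
A^2_\mu:&\quad m(x,\rho_1,\rho_{01}^{\,i},\rho_0)=V^{i+1}x,\\
A^1_{\lambda'},\ A^2_{\lambda'}:&\quad m(y,\rho_0,\rho_{30}^{\,i},\rho_3)=y,
\end{align*}
for $i\geq0$. Here $\rho^{\,i}$ means $i$ consecutive inputs equal to $\rho$. In particular $A^1_{\lambda'}\boxtimes M_1$ and $A^2_{\lambda'}\boxtimes M_2$ are the same complex.

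For $j=1,2$, the pairing theorem gives homotopy equivalences from the Floer complexes of the two closed diagrams, counting disks which miss $z_j$, to $A^j_\mu\boxtimes M_j$ and $A^j_{\lambda'}\boxtimes M_j$. We use the equivalences from the proof by time dilation~\cite[Chapter~9 and Section~11.4]{LOT}, with one choice of generic data for both values of $j$.

These equivalences are defined by counting curves in the two halves of the diagram. The basepoint enters only in that curves which cover it are discarded. So the equivalences for $j=1$ and $j=2$ count the same curves in every class which misses both $z_1$ and $z_2$. This has two consequences.
\begin{enumerate}
\item[(a)] For the meridional filling, the two equivalences agree modulo $U$ and $V$.
\item[(b)] For the longitudinal filling, the two equivalences are equal, since a class misses $z_1$ if and only if it misses $z_2$.
\end{enumerate}

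Now compose with the maps induced by one homotopy equivalence $g\colon M\to M(\Gamma)$. The sums involved are finite, because $D_{23}$, $D_{01}$ and $D_{30}$ are nilpotent on both $M$ and $M(\Gamma)$. Property (a) persists, since modulo $U$ and $V$ both induced maps are the component $g_\emptyset$. Property (b) persists, since both induced maps use only the intervals $\emptyset$, $0$, $3$ and $30$.

\begin{lemma}\label{lemma:Complex}
The resulting maps for the meridional filling combine to give a graded homotopy equivalence $CFK(Y,K)\otimes\Ring\to C(\Gamma)$.
\end{lemma}

\begin{proof}
On the horizontal edges of $\Gamma$, the differentials of $A^1_\mu\boxtimes M(\Gamma)_1$ and $A^2_\mu\boxtimes M(\Gamma)_2$ are
\[ \sum_{i\geq0}U^{i+1}D_2D_{23}^{\,i}D_3\qquad\text{and}\qquad\sum_{i\geq0}V^{i+1}D_0D_{01}^{\,i}D_1. \]
By Subsection~\ref{subsec:Coefficients}, the first sum counts the left turns and the second counts the right turns. So these complexes are the quotients of $C(\Gamma)$ by $V$ and by $U$.

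The ring $\Ring$ is the fiber product of $\F[U]$ and $\F[V]$ over $\F$. By (a), our two equivalences are therefore the reductions of a single chain map over $\Ring$. It respects gradings, because the pairing theorem and $g$ do. It is a homotopy equivalence modulo $U$ and $V$, and both complexes are free and finitely generated. Hence it is a homotopy equivalence.
\end{proof}

\subsection{The two-handle map}

Superimposing $\mathcal H_{\lambda'}$ and $\mathcal H_\mu$, and gluing to $\mathcal H$, gives a Heegaard triple for the two-handle cobordism $W$ from $X(\lambda')$ to $Y$. Counting triangles which miss $z_j$, in all $\SpinC$ structures, gives maps
\[ F_1\colon\HFa(X(\lambda'))\to\HFa(Y,z),\qquad F_2\colon\HFa(X(\lambda'))\to\HFa(Y,w). \]
The two sources are identified by moving $z_1$ to $z_2$ inside their common region.

\begin{lemma}\label{lemma:Commute}
We have $\Psi\circ F_2=F_1$.
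\end{lemma}

\begin{proof}
Both sides are maps induced by $W$ and a path, and the two paths have the same endpoints. Both paths lie in the part of $W$ described by the genus one triple. This part is a thickened solid torus neighborhood of $K$, with a two-handle attached along $K$. It is simply connected, so the paths are homotopic.
\end{proof}

To compute $F_j$, set $U=1$ in $A^1_\mu$ and $V=1$ in $A^2_\mu$. The pairing theorem for triangles~\cite[Section~5]{LOT2} says that, under the equivalences above, $F_j$ is induced by $f_j\boxtimes\id$. Here $f_j\colon A^j_{\lambda'}\to A^j_\mu$ is a morphism which does not depend on $X$.

\begin{lemma}\label{lemma:Morphisms}
Up to homotopy, $f_j$ takes the value $x$ on the following inputs, and vanishes on all others:
\begin{align*}
f_1:&\quad (y,\rho_{23}^{\,i},\rho_2),\quad (y,\rho_0,\rho_{30}^{\,i});\\
f_2:&\quad (y,\rho_{01}^{\,i},\rho_0),\quad (y,\rho_0,\rho_{30}^{\,i+1}),\quad (y,\rho_0,\rho_{30}^{\,i},\rho_{301},\rho_{01}^{\,k},\rho_0).
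\end{align*}
Here $i,k\geq0$.
\end{lemma}

\begin{proof}
We first check that the formulas define morphisms. A term in the $A_\infty$ relation arises by splitting one of the listed inputs into two factors, by applying an operation of $A_{\lambda'}$ first, or by applying an operation of $A_\mu$ last.

The splittings $\rho_{30}=\rho_3\cdot\rho_0$ and $\rho_{301}=\rho_3\cdot\rho_{01}$ cancel terms in which $A_{\lambda'}$ acts first. The splittings $\rho_{23}=\rho_2\cdot\rho_3$, $\rho_{01}=\rho_0\cdot\rho_1$ and $\rho_{301}=\rho_{30}\cdot\rho_1$ cancel terms in which $A_\mu$ acts last. For $f_2$ this accounts for all terms. For $f_1$ there remain the inputs $(y,\rho_0,\rho_{30}^{\,i},\rho_3,\rho_{23}^{\,k},\rho_2)$. Each of these occurs twice, once with $A_{\lambda'}$ acting first and once with $A_\mu$ acting last.

Neither module has an operation $m_1$, or an operation $m_2$ with a non-idempotent input. So a null-homotopic morphism vanishes on every input $(y,\rho_I)$. The two morphisms just defined do not, so they are homotopically non-trivial.

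By~\cite{LOT3}, the space of morphisms up to homotopy is $\HFa(S^3)=\F$. It remains to see that $f_j$ is non-trivial. Pairing $f_j$ with a suitable solid torus gives the map $\HFa(S^2\times S^1)\to\HFa(S^3)$ induced by a cancelling two-handle, and this map is onto.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:Same}]
By Lemma~\ref{lemma:Complex}, only the flip map remains to be identified. Lemma~\ref{lemma:Morphisms} applies directly to the bounded structures $M_j$. We may then transport the computation to $M(\Gamma)$ along $g$. The sums remain finite, because every input in the lemma consists of repetitions of $\rho_{23}$, $\rho_{01}$ or $\rho_{30}$, and at most three other elements.

Fix a passage, and let $\eta=\eta_2$ in its chain~\eqref{eq:Passage}. The only arrows leaving $\eta$ are labelled $23$ and $01$. Thus $y\otimes\eta$ is a cycle in the complex for $X(\lambda')$. By (b), it represents the same class $\xi\in\HFa(X(\lambda'))$ for both basepoints.

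The inputs in Lemma~\ref{lemma:Morphisms} which begin with $\rho_0$ contribute nothing on $y\otimes\eta$. Following the chain forwards, and its complementary arrows backwards, we find
\[ F_1(\xi)=\Big[\sum_i D_2D_{23}^{\,i}\,\eta\Big]=[e^+],\qquad F_2(\xi)=\Big[\sum_i D_0D_{01}^{\,i}\,\eta\Big]=[e^-]. \]
By Lemma~\ref{lemma:Commute}, $\Psi[e^-]=[e^+]$. The classes $[e^-]$ form a basis, so $\Psi=\phi(\Gamma)$.
\end{proof}

\section{Strip complexes}\label{sec:Strips}

The mapping cone of~\cite{RatSurg} strings together copies of the knot complex along flip maps. We do the same with finitely many copies, keeping each copy whole.

\begin{defn}
Let $a<b$ be integers. A \emph{strip complex} $S$ over $[a,b]$ consists of the following data.
\begin{itemize}
\item For each half-integer $c\in(a,b)$, a finite-dimensional $\Z$-graded $\F$-vector space $H_c$. It has a differential $\partial^+$ which strictly lowers the grading, and a differential $\partial^-$ which strictly raises it. The differentials need not be homogeneous.
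\item For each integer $x\in(a,b)$, an isomorphism
\[ \phi_x\colon H_*(H_{x-1/2},\partial^+)\longrightarrow H_*(H_{x+1/2},\partial^-). \]
\end{itemize}
The \emph{ends} of $S$ are $B_a=H_*(H_{a+1/2},\partial^-)$ and $B_b=H_*(H_{b-1/2},\partial^+)$.

A \emph{morphism} $f$ consists of chain maps $f^\pm_c$ for $\partial^\pm$. We require that $f_c^+$ does not raise the grading, that $f_c^-$ does not lower it, and that the two have the same grading-preserving part $f_c$. We also require that the induced maps on homology commute with the $\phi_x$.
\end{defn}

Direct sums, tensor products, duals and restrictions to subintervals are defined in the evident way.

\subsection{Traces}

Over $\F$, a chain map of a finite-dimensional differential space has the same trace as the map which it induces on homology. Also, $f_c^+$ and $f_c^-$ have the same trace as $f_c$. So an endomorphism $f$ of $S$ has the same trace on every $H_c$ and on both ends. We call this common value $\tr f$.

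Write $S\sim T$ if there are morphisms $f\colon S\to T$ and $g\colon T\to S$ with $\tr(gf)=1$. This relation is preserved by restriction. Call a strip complex \emph{negligible} if one of its ends is zero. The next lemma is in the spirit of Benson and Carlson's treatment of tensor products of modules~\cite{BC}.

\begin{lemma}\label{lemma:Summands}
If $\bigoplus_i S_i\sim\bigoplus_j T_j$, then $S_i\sim T_j$ for some $i$ and $j$ such that neither $S_i$ nor $T_j$ is negligible.
\end{lemma}

\begin{proof}
In terms of components, $1=\tr(gf)=\sum_{i,j}\tr(g_{ij}f_{ji})$. So some term is non-zero. If $S_i$ or $T_j$ has a zero end, then $g_{ij}f_{ji}$ vanishes on that end and has trace zero.
\end{proof}

A strip complex is a \emph{line} if both of its ends are one-dimensional. For lines, write $S\leq T$ if some morphism $S\to T$ is non-zero on the left end. Then $S\sim T$ if and only if $S\leq T$ and $T\leq S$.

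The classes of lines under $\sim$ form a partially ordered abelian group $\G[a,b]$ under tensor product. The identity has $H_c=\F$ in grading zero for every $c$. The inverse of $S$ is its dual, since evaluation and coevaluation are non-zero on the ends.

Lines over adjacent intervals can be concatenated by identifying their common end. If $f$ and $g$ exhibit an equivalence of lines, then each is non-zero on both ends. So concatenation defines a homomorphism $\G[a,b]\times\G[b,c]\to\G[a,c]$.

\subsection{Crossing paths}

A \emph{crossing path} of $[a,b]$ is a piece of a reduced edge path which enters through the wall $a$, leaves through the wall $b$, and has no other passage through either of these walls. We disregard the vertical edges of the initial and final passages.

A crossing path $P$ determines a line. The space $H_c$ is spanned by the edges crossing the column $c$, graded by height. The right turns give $\partial^+$, the left turns give $\partial^-$, and the passages give the $\phi_x$.

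The following is a version of the lexicographic order on standard complexes from~\cite{DHST}.

\begin{lemma}\label{lemma:Order}
If $P$ and $P'$ are distinct crossing paths of $[a,b]$, then exactly one of $P\leq P'$ and $P'\leq P$ holds. Consequently $[P]-[P']$ has infinite order in $\G[a,b]$.
\end{lemma}

\begin{proof}
Let $e_1,e_2,\dots$ and $e_1',e_2',\dots$ be the horizontal edges of the two paths. Suppose that they agree for exactly the first $j$ edges. We may assume that the paths leave $e_j$ on its right; the other case follows by exchanging $+$ with $-$ and reversing heights. If $j=0$, we regard both paths as beginning with a passage.

Order the possible continuations as follows:
\begin{itemize}
\item first the downward turns, by increasing length;
\item then the passages, by increasing height of the next edge;
\item then the upward turns, by decreasing length.
\end{itemize}
At the wall $b$ there is just one passage, the exit. Suppose that the continuation of $P$ precedes that of $P'$.

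We define a morphism $f\colon P\to P'$. Put $f^\pm(e_i)=e_i'$ for $i\leq j$. If both continuations are turns in the same direction, put $f^+(e_{j+1})=e'_{j+1}$; this strictly lowers height. If both are passages, put $f^-(e_{j+1})=e'_{j+1}$; this strictly raises height. All other values are zero.

When the continuations are of the same kind, $f$ is clearly a morphism. Otherwise, either $P$ turns down and $e_j'$ is a $\partial^+$-cycle, or $P$ passes and $e_j'$ is a $\partial^+$-boundary. In both cases $f$ is again a morphism. Thus $P\leq P'$.

Suppose that $g\colon P'\to P$ is non-zero on the left end. Then $e_1$ appears in $g^-(e_1')$. For $i\leq j$ the edges $e_i$ and $e_i'$ have equal heights, so $e_i$ appears in $g^+(e_i')$ if and only if it appears in $g^-(e_i')$. The chain map condition carries this coefficient across a turn, and compatibility with $\phi$ carries it across a passage. By induction, $e_i$ appears in $g^\pm(e_i')$ for all $i\leq j$.

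If the continuations are of the same kind, one more step shows that $e_{j+1}$ appears in $g^+(e'_{j+1})$ for turns, or in $g^-(e'_{j+1})$ for passages. This violates the condition on heights. If $P$ turns down and $P'$ does not, then $\partial^+g^+(e_j')\neq0$ although $\partial^+e_j'=0$. If $P$ passes and $P'$ turns up, then $g^+(e_j')$ is a boundary in which $e_j$ appears. Each case is impossible.

So $[P']-[P]$ is strictly positive in a partially ordered group, and hence has infinite order.
\end{proof}

\section{Homology cobordisms}\label{sec:Cobordism}

Let $K$ be a knot in an integer homology sphere. Choose a reduced model for $CFK(Y,K)$, that is, one whose differential vanishes modulo $U$ and $V$. For an interval $I$, define a strip complex $S_I(K)$ as follows. Each $H_c$ is $\widehat{HFK}(Y,K)$ with its Alexander grading. The maps $\partial^+$ and $\partial^-$ are the vertical and horizontal differentials, and each $\phi_x$ is $\Psi$.

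\begin{prop}\label{prop:Invariance}
If $K$ and $K'$ are rationally homology concordant, then $S_I(K)\sim S_I(K')$ for every $I$.
\end{prop}

\begin{proof}
In the notation of Subsection~\ref{subsec:Maps}, choose $\SpinC$ structures with $\spinc_{c+1}=\spinc_c+\PD[A]$. Let $f_c^+$ and $f_c^-$ be the vertical and horizontal specializations of $F_{\spinc_c}$. They satisfy the conditions on gradings, and their common grading-preserving part is the specialization at $U=V=0$.

On homology, $f_c^+$ and $f^-_{c+1}$ are both induced by $(W,\spinc_c)$. Their paths cobound a rectangle in $A$ with arcs of $K$ and $K'$. So they commute with the flip maps, and we obtain a morphism $f\colon S_I(K)\to S_I(K')$. The reversed cobordism gives a morphism $g$ in the opposite direction.

The map $g_cf_c$ is the specialization at $U=V=0$ of an endomorphism $E$ of $CFK(Y,K)$ of bidegree $(0,0)$. The trace of $E$ is an element of $\F[U,V]$ of bidegree $(0,0)$, hence a constant. We may therefore compute it at $U=V=1$. There the complex has homology $HF^\infty(Y)/(U-1)=\F$, on which $E$ is an isomorphism. Thus $\tr(gf)=1$.
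\end{proof}

\begin{prop}\label{prop:Kunneth}
For knots $K$ and $J$ in integer homology spheres, $S_I(K\#J)\cong S_I(K)\otimes S_I(J)$.
\end{prop}

\begin{proof}
The K\"unneth equivalence is induced by a pair of pants in the one-handle cobordism from the disjoint union to the connected sum~\cite[Section~5]{ZemkeSum}. It is an isomorphism on reduced models.

Its vertical and horizontal specializations are the maps induced by two trivalent trees in the pair of pants, one through the $w$ basepoints and one through the $z$ basepoints~\cite{ZemkeLink}. The trees become isotopic after their endpoints are slid along the three knots. So the equivalence carries $\Psi\otimes\Psi$ to $\Psi$.
\end{proof}

By Theorem~\ref{thm:Same}, $S_I(K)$ can be read from the lift of $\Gamma(X)$ to the plane. It is the direct sum of the pieces into which this lift is cut by the two boundary walls of $I$. The lift of an inessential component is bounded. The lift of an essential component is a finite union of periodic bi-infinite paths.

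If $I$ is long enough, each of these bi-infinite paths contains exactly one crossing path of $I$. Every other piece fails to pass through one of the two boundary walls, and so is negligible. A local system on a crossing path is trivial, so it contributes several copies of that path. Hence, for long $I$,
\begin{equation}\label{eq:Decomposition}
S_I(K)\cong\Big(\bigoplus\text{crossing paths of essential components}\Big)\oplus\Big(\bigoplus\text{negligible}\Big).
\end{equation}

\begin{proof}[\bf Proof of Theorem~\ref{thm:Cobordism}]
The map $h$ preserves longitudes, since they are determined by rational homology. Use $h(\mu)$ as the meridian of $X'$. The corresponding filling is an integer homology sphere, and this choice does not affect $\Gamma(X')$. Filling the cobordism gives a rational homology concordance between the two cores.

Apply Proposition~\ref{prop:Invariance}, Equation~\eqref{eq:Decomposition} and Lemma~\ref{lemma:Summands}. For every long $I$, some crossing path from $\Gamma(X)$ is equivalent to some crossing path from $\Gamma(X')$. By Lemma~\ref{lemma:Order}, the two paths are equal.

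There are only finitely many bi-infinite paths to consider. So one pair of them shares crossing paths of arbitrarily long intervals. Two periodic paths which share arbitrarily long pieces coincide.
\end{proof}

\section{Applications to Dehn fillings}\label{sec:Fillings}

\begin{proof}[\bf Proof of Theorem~\ref{thm:Simple}]
A manifold with two $L$-space fillings is of simple loop type~\cite{HRRW}. This means in particular that its invariant consists of one curve, with a local system of rank one, in each $\SpinC$ structure. The exterior $X$ of $K$ has only one $\SpinC$ structure, so $\Gamma(X)$ is a single curve.

By Theorem~\ref{thm:Cobordism}, this curve is a component of $\Gamma(X')$. Now apply Equation~\eqref{eq:Pairing} with $\alpha=\mu$.
\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{cor:Seifert}]
Suppose that a fiber $K\subset Y$ bounds a piecewise-linear disk in a rational homology ball. Remove a neighborhood of an arc in the disk containing all of its cone points. This gives a rational homology concordance from $K$ to a knot in $S^3$.

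The exterior of $K$ is Seifert fibered over the disk, so it has an interval of $L$-space fillings~\cite[Section~5]{RR}. By Theorem~\ref{thm:Simple}, $Y$ is an $L$-space. Thus $Y$ is $S^3$ or the Poincar\'e sphere~\cite{Eftekhary}. The latter has non-zero correction term and bounds no rational homology ball~\cite{AbsGraded}.
\end{proof}

We recall the shape of $\gamma_0$ for a knot $K\subset S^3$; see~\cite{HRW2,HanselmanCosmetic}. It is invariant under rotation by $\pi$, and it is horizontal exactly when $\varepsilon(K)=0$. Otherwise, when pulled tight, it consists of one segment of odd slope $a=2\tau(K)-\varepsilon(K)$, together with vertical segments of total length $r\geq|a|$. Hence
\begin{equation}\label{eq:Rank}
i(\gamma_0,\,p\mu+q\lambda)=|p-qa|+|q|\,r.
\end{equation}
This is the contribution of $\gamma_0$ to the rank formula of~\cite[Section~9]{RatSurg}.

\begin{proof}[\bf Proof of Theorem~\ref{thm:Meridian}]
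Since $h$ preserves longitudes, the meridian of $K'$ corresponds to the slope $\mu+n\lambda$ for some integer $n$. By Theorem~\ref{thm:Cobordism}, $\gamma_0(K)$ is a component of the invariant of the exterior of $K'$. Equations~\eqref{eq:Pairing} and~\eqref{eq:Rank} give
\[ |1-na|+|n|\,r\leq\dim\HFa(S^3)=1. \]
If $n\neq0$, then $a=n=\pm1$. After reflecting, we may assume that $a=n=1$.

Then $(\tau,\varepsilon)$ is $(1,1)$ or $(0,-1)$. In either case $\nu(K)=1$~\cite{Hom}, and so $d(S^3_1(K))<0$~\cite{HomWu,NiWu}. But filling the cobordism gives a rational homology cobordism from $S^3_1(K)$ to $S^3$. This is a contradiction.
\end{proof}

\section{Cores of surgeries}\label{sec:Cores}

\subsection{Additive invariants}

Call a knot \emph{uniform} if, for long $I$, the crossing paths in~\eqref{eq:Decomposition} are all copies of the crossing path of one path $\widetilde\gamma$, which is invariant under translation by $\lambda$.

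Knots in $L$-spaces are uniform, with $\widetilde\gamma$ the lift of $\gamma_0$. So are the cores $K_n$, since their curves are those of $K$. An unknot in any homology sphere is uniform, with $\widetilde\gamma$ horizontal: its knot Floer homology lies in Alexander grading zero, so there are no turns.

Let $J$ be uniform, and orient $\widetilde\gamma$ from left to right. For $w\geq1$, let $P^w(J)$ be the crossing path of $[-w,0]$ which ends at the first passage of $\widetilde\gamma$ through the wall $0$. Let $Q^w(J)$ be the concatenation of $w$ translates of $P^1(J)$. Define
\[ \theta_w(J)=[P^w(J)]-[Q^w(J)]\in\G[-w,0]. \]

\begin{prop}\label{prop:Theta}
If $J_1,\dots,J_k$ are uniform and $\sum a_iJ_i\in\mathcal L$, then $\sum a_i\theta_w(J_i)=0$ for every $w$.
\end{prop}

\begin{proof}
Suppose first that two connected sums of uniform knots $J_i$ and $J'_j$ are rationally homology concordant. Take $I=[-L,0]$ with $L$ large. A tensor product with a negligible factor is negligible. So Propositions~\ref{prop:Invariance} and~\ref{prop:Kunneth} and Lemma~\ref{lemma:Summands} give
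\[ \bigotimes_i P^L(J_i)\sim\bigotimes_j P^L(J_j'). \]

The restriction of $P^L$ to $[-w,0]$ is the direct sum of $P^w$ and pieces whose right end is zero. Restricting and applying Lemma~\ref{lemma:Summands} again, we find that $\sum_i[P^w(J_i)]=\sum_j[P^w(J_j')]$. The same equation holds for $Q^w$, because concatenation is a homomorphism. So it holds for $\theta_w$.

For a generator $J$ of $\mathcal L$, the path $\widetilde\gamma$ passes through each wall exactly once. By periodicity $P^w(J)=Q^w(J)$, so $\theta_w(J)=0$. The proposition follows by moving the negative terms of a relation to the other side.
\end{proof}

\subsection{The curves of the cores}

Fix $K\subset S^3$ with $\varepsilon(K)\neq0$, fix the sign of $n$, and write $m=|n|$.

\begin{lemma}\label{lemma:Shear}
There are integers $m_0$ and $c$, and crossing paths $P^w_\infty$, with the following property. For $m\geq m_0$ we have $P^w(K_n)=P^w_\infty$ when $w\leq m+c$, and $P^w(K_n)\neq P^w_\infty$ when $w=m+c+1$.
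\end{lemma}

\begin{proof}
Call a vertical edge of $\widetilde\gamma$ a \emph{gate}. A reduced path is determined by its sequence of gates, with consecutive gates joined by horizontal runs. The curve $\gamma_0(K)$ is not horizontal, and it is symmetric about height zero. So its gates lie in at least two rows.

Replacing $\mu$ by $\mu+n\lambda$ shears the plane horizontally. Call the row which moves furthest to the right, among those containing gates, the \emph{extreme} row. It is the top row or the bottom row, according to the sign of $n$. After a translation, the gates in the extreme row stay fixed, and a gate at distance $d$ from that row moves to the left by $md$.

Let $g_1$ be the first gate in the extreme row whose position is at least $1$. By periodicity, the original positions of the gates preceding $g_1$ are bounded above. So for large $m$, the gate $g_1$ is the first of all gates with position at least $1$. The first passage through the wall $0$ occurs on the run leading to it.

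Let $g_0$ be the last gate before $g_1$ which is not in the extreme row. It lies in the adjacent row, at position $x_0-m$, where $x_0$ is independent of $m$. From $g_0$ to the first passage through the wall $0$, the path consists of a long rightward run followed by a piece independent of $m$. Prolong this run infinitely to the left, and let $P^w_\infty$ be the final crossing path of $[-w,0]$ in the result.

For $w<m-x_0$ we have $P^w(K_n)=P^w_\infty$. For $w=m-x_0+1$ the two differ, since only the first contains $g_0$. For $w=m-x_0$ they agree if and only if $g_0$ is a passage rather than a turn.

This last condition depends on the side from which the path reaches $g_0$. If the preceding gate is in the same row, the side is unaffected by the shear. If it is in another row, the side is determined by that row once $m$ is large. So the lemma holds with $c=-x_0$ or $c=-x_0-1$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:Cores}]
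Let $Q^w_\infty$ be the concatenation of $w$ translates of $P^1_\infty$, and put $\theta^\infty_w=[P^w_\infty]-[Q^w_\infty]$. Enlarge $m_0$ so that $m_0+c\geq1$. If some $\theta^\infty_{w_0}$ is non-zero, enlarge it further so that $m_0+c\geq w_0$.

Suppose that $\sum a_nK_n\in\mathcal L$, where the indices have the chosen sign, $|n|\geq m_0$, and not all $a_n$ vanish. We claim that
\[ \Big(\sum a_n\Big)\,\theta^\infty_w=0\qquad\text{for all } w. \]
This is clear if every $\theta^\infty_w$ is zero. Otherwise, Proposition~\ref{prop:Theta} and Lemma~\ref{lemma:Shear} give $(\sum a_n)\theta^\infty_{w_0}=0$. By Lemma~\ref{lemma:Order}, $\theta^\infty_{w_0}$ has infinite order, so $\sum a_n=0$.

Now choose $n$ with $a_n\neq0$ and $|n|$ minimal, and put $w=|n|+c+1$. Every other knot in the relation has $P^w=P^w_\infty$, and all of the knots have $Q^w=Q^w_\infty$. Proposition~\ref{prop:Theta} and the claim give
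\[ a_n\big([P^w(K_n)]-[P^w_\infty]\big)=0. \]
The two paths are distinct by Lemma~\ref{lemma:Shear}. This contradicts Lemma~\ref{lemma:Order}.
\end{proof}

\end{document}
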